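\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathbb F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dminus}{\mathbin{\dot{-}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The universal theory of $\R$ is not computable]{A short proof that the universal theory of the hyperfinite II$_1$ factor is not computable}
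\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Goldbring and Hart that the universal theory of the hyperfinite II$_1$ factor is not computable. It uses neither MIP*=RE nor the internality theorem of Alekseev, Liu and Thom. Beyond textbook material, it relies only on property (T) for groups of elementary matrices and on Slobodskoi's undecidability theorem for finite groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\R$ is the hyperfinite II$_1$ factor. This note is devoted to a proof of the following theorem of Goldbring and Hart \cite{GH}:

\begin{thm*}
The universal theory of $\R$ is not computable.
\end{thm*}

Informally, given a continuous expression in the traces of $*$-polynomials, one cannot effectively approximate its supremum over the contractions of $\R$. The formal definition is recalled in Section 2.

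The proof in \cite{GH} is a reduction from \textbf{MIP*=RE} \cite{MIP}, and nearly all of its difficulty lies in that theorem. Two algebraic proofs of MIP*=RE have recently appeared, one by Fu, Qin, Xu and Yao \cite{FQXY} and one by Fu, Yu, Zhang and Zhao \cite{FYZZ}. Both rest on the work of Alekseev, Liu and Thom \cite{ALT}, the first by way of \cite{WZ}. The \textbf{internality theorem} of \cite{ALT} says that the relative commutant of a tuple with spectral gap in a matrix ultraproduct is an ultraproduct of subalgebras.

We use none of these results. Instead we prove the following statement directly and combine it with a 1981 theorem of Slobodskoi.

\begin{thm*}
For every finitely presented group $K$ there are an explicit group $G$ with property (T) and elements $z_k\in G$, for $k\in K$, such that $k$ survives in a finite quotient of $K$ if and only if $z_k$ survives under a homomorphism from $G$ to the unitary group of a matrix ultraproduct.
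\end{thm*}

The closest earlier argument is the soundness proof of \cite{FYZZ}. There too one encodes the problem in elementary matrices, passes to an ergodic component, shows that the involutions obeying certain identities are separated and self-correcting, and groups approximate solutions into a finite structure. We claim no novelty for this plan, whose last step goes back to Kun and Thom \cite{KT}. The proof below is shorter for three reasons.
\begin{enumerate}
\item \emph{Internality is not needed.} It suffices to find one irreducible piece of an approximate representation, and this can be done by averaging. Nothing has to be orthogonalized, and no subalgebra or probability space is reconstructed at the matrix level. A single formula of continuous logic does that job.
\item \emph{No gap is needed.} If the universal theory were computable, then strict inequalities between its values would be effectively enumerable, and this is already contradictory. So there are no games, no low-degree test, and no tracking of errors in relators.
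\item \emph{No algebra has to be recovered.} The group $K$ acts on the relevant set of involutions by conjugation with diagonal matrices, so a finite quotient of $K$ can be read off at once.
\end{enumerate}
Because of (2), we do not reprove MIP*=RE itself.

In Section 3 we pass to a homomorphism with trivial relative commutant. The conclusion is a weak form of the expander decomposition of \cite{ALT}, and the tools have counterparts there. Choosing almost invariant pieces of least rank and improving them is due to Kun \cite{Kun} for graphs. The matrix version and the use of resolvents appear in \cite[Sections 2--4]{ALT}, and the passage to spectral projections is Connes' trick \cite{Connes}. In Section 4 we adapt the majority argument of Blum, Luby and Rubinfeld \cite{BLR} to ergodic actions. Section 5 completes the proof. Block triangular Kazhdan groups with large center, like the one used here, occur in \cite{Cor}, and commuting involutions are placed in the center of an auxiliary group in \cite{FQXY}.

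\section{A little logic and group theory}

We write $\tau$ for the trace of a tracial von Neumann algebra, $\|x\|_2=\tau(x^*x)^{1/2}$, and $r\dminus s=\max(r-s,0)$. A \textbf{universal sentence} has the form $\sigma=\sup_x\varphi(x)$, where $x$ ranges over tuples of contractions and $\varphi$ is quantifier-free. Our formulae $\varphi$ will be built from $2$-norms of integer $*$-polynomials using only $1$, $+$ and $\dminus$, so they are restricted in the sense of \cite{GH}.

\begin{defn}
The universal theory of $\R$ is \textbf{computable} if some algorithm, given a restricted universal sentence $\sigma$ and a rational $\delta>0$, outputs a rational interval of length less than $\delta$ that contains the value $\sigma^\R$.
\end{defn}

Fix a nonprincipal ultrafilter $\U$ on $\mathbb N$. Limits and the phrase ``almost all $n$'' refer to $\U$. A \textbf{matrix ultraproduct} is a tracial ultraproduct $\prod_\U M_{d_n}(\mathbb C)$, where the $d_n$ may be bounded. Its contractions, projections and unitaries lift to sequences of the same kind.

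If a group $H$ has property (T) and $S$ is a finite generating set, then there is a constant $C$ such that, for every vector $\xi$ in every unitary representation $\mathcal H$ of $H$,
\begin{equation}\label{T}
\dist(\xi,\mathcal H^H)\le C\max_{s\in S}\|s\xi-\xi\|.
\end{equation}
When $H$ acts on a tracial von Neumann algebra preserving the trace, the fixed vector nearest to an element $x$ is the conditional expectation of $x$ onto the fixed point algebra. Property (T) passes to quotients and extensions, and to any group that is a product $H_1\cdots H_m$ of subgroups with property (T). See \cite{BHV} for background.

For a unital ring $R$, let $\EL_n(R)$ be the group generated by the \textbf{elementary matrices} $E_{ij}(r)$, $i\ne j$, which differ from the identity only by having $r$ in position $(i,j)$. We quote two results.

\begin{fact}[Ershov and Jaikin-Zapirain \cite{EJ}, Kassabov \cite{Kas}]\label{EJ}
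If $R$ is a finitely generated unital ring and $n\ge3$, then $\EL_n(R)$ and $\EL_n(R)\ltimes R^n$ have property (T).
\end{fact}

The second assertion combines the first with relative property (T) for the pair $(\EL_2(R)\ltimes R^2,R^2)$. Passing to the opposite ring shows that it holds for row vectors as well as column vectors.

\begin{fact}[Slobodskoi \cite{Slo}; see {\cite[Section 2]{BW}} for this form]\label{Slo}
There is a finitely presented group in which no algorithm decides whether a given word is trivial in every finite quotient.
\end{fact}

We now define our groups. Let $K$ be a finitely presented group, let $q$ be a power of $2$, to be fixed in Section 4, and put $R=\F_q[K]$. Let $G\le\GL_{12}(R)$ consist of the matrices
\[
\begin{pmatrix} g&*&*\\0&h&*\\0&0&1\end{pmatrix},\qquad g\in\EL_8(R),\quad h\in\EL_3(R).
\]
Then $G=\Lambda\rtimes\Gamma$, where $\Gamma=\EL_8(R)$ is the upper left block and $\Lambda$ is defined by $g=1$. Let $e_1,\dots,e_8$ be the standard basis of $R^8$. Let $P\le\Gamma$ be generated by the $E_{ij}(r)$ with $j\ne1$. Thus $P\cong\EL_7(R)\ltimes R^7$, and $P$ fixes $e_1$.

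\begin{lem}\label{groups}
The groups $\Gamma$, $P$, $\Lambda$ and $G$ have property (T). For $\Gamma$ and $P$, inequality \eqref{T} holds with $S$ a finite set of elementary matrices and with $C$ independent of $q$.
\end{lem}

\begin{proof}
For $\Gamma$ and $P$, apply Fact \ref{EJ} to the ring $\F_2[t][K]$, which maps onto $R$ for every $q$. The group $\Lambda$ contains nine copies of $\EL_3(R)\ltimes R^3$, one for each of the first eight rows and one for the last column. Since $E_{i,12}(r)=[E_{i,9}(r),E_{9,12}(1)]$ for $i\le8$, every element of $\Lambda$ is a product of boundedly many elements of these subgroups. Hence $\Lambda$ has property (T), and so does the extension $G$.
\end{proof}

For $v\in R^8$, put $\zeta(v)=\prod_{i\le8}E_{i,12}(v_i)$. These elements are central in $\Lambda$, and
\begin{equation}\label{zeta}
\zeta(v+w)=\zeta(v)\zeta(w),\qquad \zeta(v)^2=1,\qquad g\zeta(v)g^{-1}=\zeta(gv)\quad(g\in\Gamma).
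\end{equation}
Finally, for $k\in K$, put $z_k=E_{1,12}(1+k)$.

\section{Passing to a trivial relative commutant}

In this section, $G$ may be any discrete group with property (T).

\begin{prop}\label{ergodic}
Let $z\in G$. Suppose that some homomorphism from $G$ to the unitary group of a matrix ultraproduct does not kill $z$. Then there is such a homomorphism $\pi:G\to U(M)$ with $\pi(z)\ne1$ and $\pi(G)'\cap M=\mathbb C$.
\end{prop}

On matrices, $\Tr$, $\|\cdot\|_\HS$ and $\|\cdot\|_1$ denote the \emph{unnormalized} trace, Hilbert--Schmidt norm and trace norm. Fix a finite generating set $S$ of $G$, and list as $r_1,r_2,\dots$ all words in $S$ that are trivial in $G$. For a tuple $u\in U(d)^S$, put
\[
\partial(x)=\sum_{s\in S}\|[u_s,x]\|_\HS^2,\qquad H=\sum_{i\ge1}2^{-i}(r_i(u)-1)^*(r_i(u)-1).
\]
Call a nonzero projection $p$ \textbf{$(\gamma,\delta)$-good} for $u$ if $\partial(p)\le\gamma\Tr p$ and $\Tr(pH)\le\delta\Tr p$.

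\begin{lem}\label{improve}
For each $c\in(0,1)$ there is $\gamma>0$ such that, for each $\alpha>0$, there is $\delta\in(0,1)$ with the following property. If $p$ is $(\gamma,\delta)$-good for a tuple $u$ of any dimension, then some positive contraction $y$ satisfies
\[
\|y-p\|_\HS\le\frac c4\|p\|_\HS,\qquad \rank y\le16\Tr p,\qquad \sum_{s}\|[u_s,y]\|_1\le\alpha\Tr p.
\]
\end{lem}

\begin{proof}
Take $C$ as in \eqref{T} and choose $\gamma$ with $C\sqrt\gamma\le c/10$. If no $\delta$ works for some $\alpha$, choose counterexamples $(u^n,p_n)$ in dimension $d_n$ with $\delta\to0$. The free group on $S$ acts by conjugation on the ultraproduct of the Hilbert spaces $M_{d_n}(\mathbb C)$, normed by $\|\cdot\|_\HS/\|p_n\|_\HS$. The vectors fixed by all the $r_i$ form a representation of $G$. It contains $(p_n)$, because
\[
\|[r_i(u^n),p_n]\|_\HS^2\le4\|(r_i(u^n)-1)p_n\|_\HS^2\le2^{i+2}\Tr(p_nH).
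\]
By \eqref{T}, there is an invariant vector $(x_n)$ within $c/10$ of $(p_n)$. Taking real parts, we may assume that the $x_n$ are self-adjoint.

Let $\chi(t)=\min(1,\max(0,2t-1))$ and $y_n=\chi(x_n)$. As $\chi$ is $2$-Lipschitz on $\mathbb R$, it is $2$-Lipschitz for $\|\cdot\|_\HS$ on self-adjoint matrices. Since $\chi(p_n)=p_n$, the vector $(y_n)$ is within $c/5$ of $(p_n)$, and it is invariant. Also $\rank y_n\le4\|x_n\|_\HS^2\le16\Tr p_n$ for almost all $n$. Hence
\[
\|[u^n_s,y_n]\|_1\le(32\Tr p_n)^{1/2}\|[u^n_s,y_n]\|_\HS=o(\Tr p_n).
\]
So $y_n$ has all three properties for almost all $n$, a contradiction.
\end{proof}

\begin{lem}\label{resolvent}
Let $(y_t)_{0\le t\le T}$ be a piecewise constant path of positive contractions in $M_d(\mathbb C)$. Put $A_t=(1+\int_0^ty_s\,ds)^{-1}$ and $b_t=-\frac{d}{dt}A_t=A_ty_tA_t$. Then, for every unitary $v$,
\[
\int_0^T\|[v,b_t]\|_\HS^2\,dt\le18\int_0^T\|[v,y_t]\|_1\,dt.
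\]
\end{lem}

\begin{proof}
We drop the index $t$ and write $x'=vxv^*$. Put $B=A^{-1}$, $\bar A=2(B+B')^{-1}$, $\Sigma=A+A'$ and $\Delta=A-A'$. Then
\[
2\bar A=4A\Sigma^{-1}A'=(\Sigma+\Delta)\Sigma^{-1}(\Sigma-\Delta)=\Sigma-\Delta\Sigma^{-1}\Delta,
\]
so $\Sigma-2\bar A\ge\Delta^2/2$. The function
\[
\Psi=2\log\det\tfrac12(B+B')-\log\det B-\log\det B'
\]
vanishes at $t=0$ and is nonnegative, by concavity of $\log\det$. Its derivative is
\[
-\Tr\big(y(\Sigma-2\bar A)\big)+\Tr\big((y'-y)(\bar A-A')\big)\le-\tfrac12\|y\Delta\|_\HS^2+\|y-y'\|_1 .
\]
Thus $\int\|y\Delta\|_\HS^2\le2\int\|y-y'\|_1$. Finally, $b-b'=\Delta yA+A'y\Delta+A'(y-y')A'$ and $\|y-y'\|\le1$, so $\|b-b'\|_\HS^2\le8\|y\Delta\|_\HS^2+2\|y-y'\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ergodic}]
Regard $z$ as a word in $S$. For a tuple $u$, let $Z=\frac14(2-z(u)-z(u)^*)$, a positive contraction. Lifting the given homomorphism, we find $c\in(0,1)$ and tuples $u\in U(d)^S$, with $d$ varying, for which $\Tr Z>7cd$ and $\Tr H/d$ is arbitrarily small. Let $\gamma$ be given by Lemma \ref{improve} for this $c$.

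Fix $n\ge1$. Choose $\alpha>0$ with $96\sqrt{|S|\alpha}/c^2\le c/(2n)$, and let $\delta$ be given by Lemma \ref{improve}. Then choose $u$ with $\Tr Z>7cd$ and $\Tr H\le c\delta d/(2n)$.

\smallskip
\emph{Step 1: a greedy path.} We build a path $(y_t)$ in time steps of length $c/4$, using the notation of Lemma \ref{resolvent}. Suppose that a step is to begin at time $t_0$. If $\Tr(A_{t_0}Z)<cd$, stop and put $T=t_0$. Otherwise choose a $(\gamma,\delta)$-good projection $p$ of least rank subject to
\[
\re\Tr(pA_{t_0}Z)\ge c\Tr p.
\]
The identity is a candidate, so $p$ exists. During this step, let $y_t$ be the contraction that Lemma \ref{improve} provides for $p$, and let $m_t=\Tr p$. Since $\|A_t-A_{t_0}\|\le c/4$ during the step, minimality gives
\begin{equation}\label{minimal}
\Tr p'\ge m_t\quad\text{if $p'$ is $(\gamma,\delta)$-good and }\re\Tr(p'A_tZ)\ge\tfrac54c\Tr p'.
\end{equation}
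By Cauchy--Schwarz, $\|pA_{t_0}\|_\HS\ge c\|p\|_\HS$. Hence $\|y_tA_t\|_\HS\ge\frac c2\|p\|_\HS$, and so $\Tr b_t\ge c^2m_t/4$. As $\int_0^tb_s\,ds=1-A_t\le1$ and $m_t\ge1$, the construction stops. Moreover, using Lemma \ref{resolvent} for the second inequality,
\begin{equation}\label{budget}
\int_0^Tm_t\,dt\le\frac{4d}{c^2},\qquad\int_0^T\partial(b_t)\,dt\le\frac{72\alpha d}{c^2}.
\end{equation}

\smallskip
\emph{Step 2: choosing one projection.} For $\lambda>0$, let $e=e_{t,\lambda}$ be the spectral projection of $b_t$ for $(\lambda,\infty)$. Then $\int_0^\infty e\,d\lambda=b_t$ and $\Tr e\le\rank b_t\le16m_t$. In an eigenbasis of $b_t$, with eigenvalues $\lambda_i$,
\[
\int_0^\infty\partial(e)\,d\lambda=\sum_{s,i,j}|(u_s)_{ij}|^2|\lambda_i-\lambda_j|\le\big(32|S|m_t\,\partial(b_t)\big)^{1/2}.
\]
Here we applied Cauchy--Schwarz to the terms with $\lambda_i\ne0$ or $\lambda_j\ne0$. Now integrate over $t$ as well. By \eqref{budget}, Cauchy--Schwarz, the inequality $\iint e\le1$, and our choices of $\alpha$ and $u$,
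\[
\iint\partial(e)\le\frac{cd}{2n},\qquad\iint\Tr(eH)\le\frac{c\delta d}{2n},\qquad\iint\Tr e\le d.
\]
On the other hand, $\frac d{dt}A_t^2=-(b_tA_t+A_tb_t)$ and $\Tr(A_T^2Z)\le\Tr(A_TZ)<cd$, so
\[
\iint\re\Tr(eA_tZ)=\tfrac12\Tr\big((1-A_T^2)Z\big)>3cd.
\]
Consequently there are $t$ and $\lambda$ with
\[
\re\Tr(eA_tZ)>2c\Tr e+n\,\partial(e)+\frac n\delta\Tr(eH).
\]
The left side is at most $\Tr e$. Hence $e$ is nonzero and $(1/n,\delta/n)$-good, and $\re\Tr(eA_tZ)>2c\Tr e$.

\smallskip
\emph{Step 3: the limit.} Now let $n$ vary. Write $u^n,d_n,\delta_n,H_n,Z_n,e_n$ for the objects above, and $A^{(n)}$ for $A_t$ at the chosen time. Form the matrix ultraproduct $N=\prod_\U e_nM_{d_n}(\mathbb C)e_n$, with normalized traces on the corners. Since $e_n$ is $(1/n,1/n)$-good, $s\mapsto(e_nu^n_se_n)$ defines a homomorphism $\rho:G\to U(N)$. The element $Y=(e_nA^{(n)}Z_ne_n)$ satisfies $\re\tau(Y)\ge2c$, and
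\[
Y=(e_nA^{(n)}e_n)\cdot\tfrac14\big(2-\rho(z)-\rho(z)^*\big).
\]

Partition $1$ into finitely many nonzero projections of $\rho(G)'\cap N$, each of which is either minimal in that algebra or of trace less than $1/16$. One of them, say $p$, satisfies $\re\tau(pY)\ge2c\tau(p)$. Lift it to projections $p_n\le e_n$. Then
\[
\partial(p_n)\le\sum_s\|[e_nu_s^ne_n,p_n]\|_\HS^2+\partial(e_n)=o(\Tr e_n),\qquad\Tr(p_nH_n)\le\frac{\delta_n}n\Tr e_n.
\]
As $\tau(p)>0$, the projection $p_n$ is $(\gamma,\delta_n)$-good for almost all $n$. So \eqref{minimal} applies to it and gives $\Tr p_n\ge\Tr e_n/16$. Therefore $\tau(p)\ge1/16$, and $p$ is minimal.

Put $M=pNp$, which is again a matrix ultraproduct, and $\pi(g)=\rho(g)p$. Minimality of $p$ says that $\pi(G)'\cap M=\mathbb Cp$. Since $Yp\ne0$, we have $\pi(z)\ne p$.
\end{proof}

\section{A linearity test}

We return to the groups of Section 2. Suppose that $\Gamma$ acts on an abelian tracial von Neumann algebra $D$, preserving the trace and fixing only the scalars. We think of projections in $D$ as events, or as $\{0,1\}$-valued functions, and write $\oplus$ for addition modulo $2$. Thus $f\oplus f'=(f-f')^2$ and $\tau(f\oplus f')=\|f-f'\|_2^2$. In this section the letter $C$ denotes various constants that depend only on $K$, and not on $q$ or the action.

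Let $f\in D$ be a $P$-invariant projection. For nonzero $a\in\F_q^8$, put $f_a=gf$, where $g\in\SL_8(\F_q)$ and $ge_1=a$. This is well defined because $P$ contains the stabilizer of $e_1$ in $\SL_8(\F_q)$. We have $gf_a=f_{ga}$ for $g\in\SL_8(\F_q)$, and
\begin{equation}\label{local}
E_{ij}(r)f_a=f_a\qquad\text{for all $r\in R$, whenever $a_j=0$.}
\end{equation}
To see this, choose $g\in\SL_8(\F_q)$ with first column $a$ and $j$th row $(0,1,0,\dots,0)$. Then $g^{-1}E_{ij}(r)g$ differs from the identity only in the off-diagonal entries of its second column, so it lies in $P$.

For linearly independent $a,b\in\F_q^8$, put $\beta(a,b)=f_a\oplus f_b\oplus f_{a+b}$. Its trace does not depend on $a$ and $b$, and we denote it by $\epsilon(f)$.

\begin{defn}
$X$ is the set of $P$-invariant projections $f\in D$ with $\epsilon(f)=0$.
\end{defn}

\begin{lem}\label{indep}
Let $\omega(a,b)$ stand either for $f_a$ or for $\beta(a,b)$, and let $\epsilon$ be its trace. If $a,b,a',b'\in\F_q^8$ are linearly independent, then
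\[
\tau\big(\omega(a,b)\,\omega(a',b')\big)\le\epsilon^2+C\epsilon/q.
\]
\end{lem}

\begin{proof}
The left side is a number $\nu$ that does not depend on the quadruple, since $\SL_8(\F_q)$ is transitive on independent quadruples. Consider the averages
\[
y=\frac1q\sum_{t\in\F_q}\omega(e_1+te_3,e_2+te_4),\qquad y'=\frac1q\sum_{t\in\F_q}\omega(e_5+te_7,e_6+te_8).
\]
Any two of these $2q$ pairs form an independent quadruple. Hence $\|y\|_2^2=\|y'\|_2^2=\nu+(\epsilon-\nu)/q$ and $\tau(yy')=\nu$, so $\|y-y'\|_2^2\le2\epsilon/q$. By \eqref{local}, every elementary matrix fixes $y$ or $y'$, and so moves $y$ by at most $2\|y-y'\|_2$. Lemma \ref{groups} and ergodicity give $\|y-\epsilon\|_2^2\le C\epsilon/q$. Thus $\nu\le\|y\|_2^2\le\epsilon^2+C\epsilon/q$.
\end{proof}

\begin{prop}\label{test}
If $q$ is large enough, depending only on $K$, then:
\begin{enumerate}
\item distinct $f,f'\in X$ satisfy $\|f-f'\|_2\ge1/2$;
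\item every $P$-invariant projection $f\in D$ is within $C\epsilon(f)^{1/2}$ of $X$ in $2$-norm.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The set $X$ is closed under $\oplus$, so it suffices to show that each nonzero $f\in X$ has trace at least $1/4$. We have
\[
\tau(f)=\tau(f_{e_1}\oplus f_{e_3})=2\tau(f)-2\tau(f_{e_1}f_{e_3}).
\]
By Lemma \ref{indep}, $\tau(f)/2\le\tau(f)^2+C\tau(f)/q$. Hence $\tau(f)\ge1/2-C/q$.

(2) Write $\epsilon=\epsilon(f)$, and let $\eta=\epsilon^2+C\epsilon/q$ be the bound in Lemma \ref{indep}. Let $m$ be the pointwise majority of the seven \emph{votes}
\[
\xi_i=f_{e_1+e_i}\oplus f_{e_i},\qquad 2\le i\le8.
\]
Since $\xi_i\oplus f=\beta(e_1,e_i)$, we have $\tau(m\oplus f)\le7\epsilon$.

Let $W$ be the event that at least two votes differ from $m$. On $W$ there are distinct $i,j,i',j'$ with $\xi_i\ne\xi_j$ and $\xi_{i'}\ne\xi_{j'}$. Now
\[
\xi_i\oplus\xi_j=\beta(e_1+e_i,e_j)\oplus\beta(e_1+e_j,e_i).
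\]
Either pair of vectors on the right, together with either of the corresponding pairs for $i',j'$, is an independent quadruple. So Lemma \ref{indep} gives $\tau(W)\le C\eta$.

By \eqref{local}, an elementary matrix $s=E_{ij}(r)$ with $j\ne1$ fixes every vote except possibly $\xi_j$. Hence $sm=m$ off $W$. By Lemma \ref{groups} for $P$, the expectation $y$ of $m$ onto the $P$-invariant elements satisfies $\|y-m\|_2^2\le C\eta$. The $P$-invariant projection $f'=1_{\{y\ge1/2\}}$ therefore satisfies $\tau(f'\oplus m)\le C\eta$.

Define $g,h\in\SL_8(\F_q)$ by
\begin{align*}
ge_1&=e_2,& ge_2&=e_1,& ge_i&=e_1+e_i\quad(i\ge3),\\
he_1&=e_1+e_2,& he_2&=e_2,& he_i&=e_i\quad(i\ge3).
\end{align*}
For $i\ge3$ we have $g\xi_i=f_{e_1+e_2+e_i}\oplus f_{e_1+e_i}$ and $h\xi_i=f_{e_1+e_2+e_i}\oplus f_{e_i}$, so $\xi_i\oplus g\xi_i\oplus h\xi_i=0$. Off $W\cup gW\cup hW$, each of the three lists of votes has at most one dissenter. Thus some $i\ge3$ agrees with the majority in all three lists, and $m\oplus gm\oplus hm=0$ there. It follows that
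\[
\epsilon(f')=\tau(f'\oplus gf'\oplus hf')\le C\eta.
\]

If $q$ is large and $\epsilon$ is below some $\epsilon_0>0$ depending only on $K$, we conclude that $\epsilon(f')\le\epsilon/2$ and $\tau(f\oplus f')\le8\epsilon$. Iterating gives a Cauchy sequence whose limit $f''\in X$ satisfies $\tau(f\oplus f'')\le16\epsilon$. For $\epsilon\ge\epsilon_0$ the claim is trivial, since $0\in X$.
\end{proof}

We fix such a $q$ from now on. For $k\in K$, put
\[
\kappa(k)=\diag(k,k,k^{-1},k^{-1},1,1,1,1).
\]

\begin{lem}\label{action}
The matrix $\kappa(k)$ lies in $\Gamma$, and $k\cdot f=\kappa(k)f$ defines an action of $K$ on $X$.
\end{lem}

\begin{proof}
The first claim follows from Whitehead's identity, which in characteristic $2$ reads
\[
\diag(k,k^{-1})=E_{12}(k)E_{21}(k^{-1})E_{12}(k)\,E_{12}(1)E_{21}(1)E_{12}(1).
\]
The matrix $\kappa(k)$ normalizes $P$ and commutes with the copy of $\SL_2(\F_q)$ in the first two coordinates. As $f_{e_2}$ and $f_{e_1+e_2}$ are translates of $f$ by elements of that copy, $\kappa(k)$ preserves $X$. Finally, $\kappa(kl)^{-1}\kappa(k)\kappa(l)=\diag(1,1,w,w,1,1,1,1)$, where $w=klk^{-1}l^{-1}$. This matrix lies in $P$, and so fixes $X$ pointwise, because
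\[
\diag(w,1)=\diag(k,k^{-1})\diag(l,l^{-1})\diag((lk)^{-1},lk)\in\EL_2(R).\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

\begin{thm}\label{finite}
For $k\in K$, the following are equivalent:
\begin{enumerate}
\item $k$ survives in a finite quotient of $K$;
\item $z_k$ survives in a finite quotient of $G$;
\item $z_k$ survives under a homomorphism from $G$ to the unitary group of a matrix ultraproduct.
\end{enumerate}
\end{thm}

\begin{proof}
If $k$ survives in the finite quotient $\bar K$, then $z_k$ survives in the finite group $\GL_{12}(\F_q[\bar K])$. So (1) implies (2), and the regular representation shows that (2) implies (3).

Assume (3). By Proposition \ref{ergodic}, there are $M=\prod_\U M_{d_n}(\mathbb C)$ and $\pi:G\to U(M)$ with $\pi(z_k)\ne1$ and $\pi(G)'\cap M=\mathbb C$. Write $gx$ for $\pi(g)x\pi(g)^*$. Let $Q=\pi(\Lambda)'\cap M$, and let $D$ be the center of $Q$. Since $\Gamma$ normalizes $\Lambda$, it acts on $D$. An element of $D$ fixed by $\Gamma$ commutes with $\pi(G)$ and so is scalar. Thus Section 4 applies, and yields a set $X\subseteq D$ on which $K$ acts.

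\smallskip
\emph{Step 1: $k$ acts nontrivially on $X$.} As $\zeta(v)$ is central in $\Lambda$, the projection $\phi(v)=(1-\pi(\zeta(v)))/2$ lies in $D$. By \eqref{zeta}, $\phi(v+w)=\phi(v)\oplus\phi(w)$ and $g\phi(v)=\phi(gv)$ for $g\in\Gamma$. Hence $f=\phi(e_1)$ lies in $X$, and
\[
f\oplus(k\cdot f)=\phi(e_1(1+k))=(1-\pi(z_k))/2\ne0.
\]

\smallskip
\emph{Step 2: $X$ is definable.} Fix finite generating sets $S_\Lambda$ and $S_P$ of $\Lambda$ and $P$. By \eqref{T}, for a suitable $C$ the function $\ell(y)=C\max_{s\in S_\Lambda}\|sy-y\|_2$ dominates $\|y-E_Q(y)\|_2$. With $g$ and $h$ as in the proof of Proposition \ref{test}, define, for contractions $x\in M$,
\begin{align*}
\theta(x)={}&\ell(x)+\sup_{\|y\|\le1}\big(\|[x,y]\|_2-2\ell(y)\big)\\
&+\max_{s\in S_P}\|sx-x\|_2+\|x-x^*x\|_2+\|hx-(x-gx)^2\|_2 .
\end{align*}
All five terms are nonnegative and Lipschitz in $2$-norm. They vanish on $X$. For the second term, this is because $\|[x,y]\|_2=\|[x,y-E_Q(y)]\|_2\le2\ell(y)$ when $x$ commutes with $Q$.

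Conversely, we claim that $\dist(x,X)=O(\theta(x))$ in $2$-norm. The second term is at least $\sup_{y\in U(Q)}\|yxy^*-x\|_2$, which dominates $\|x-E_{Q'\cap M}(x)\|_2$. So the first two terms bound the distance from $x$ to the contraction $E_QE_{Q'\cap M}(x)$, which lies in $D$. By the third term and \eqref{T}, we may move a further $O(\theta(x))$ to a $P$-invariant contraction in $D$. By the fourth term and functional calculus, we may move a further $O(\theta(x))$ to a $P$-invariant projection $f\in D$. At $f$ the last term equals $\epsilon(f)^{1/2}$, and Proposition \ref{test}(2) proves the claim.

Fix $\delta>0$ such that $\theta(x)\le\delta$ implies $\dist(x,X)<1/20$.

\smallskip
\emph{Step 3: $X$ is an ultraproduct of finite sets.} Choose unitary lifts $(u_{\gamma,n})_n$ of $\pi(\gamma)$ for $\gamma\in G$. Let $\theta_n$ be the function on the unit ball of $M_{d_n}(\mathbb C)$ given by the same formula as $\theta$, using these lifts. Then $\theta(x)=\lim_\U\theta_n(x_n)$ whenever $x=(x_n)$ with $\|x_n\|\le1$. Let $X_n$ be a maximal subset of $\{\theta_n\le\delta\}$ whose points are pairwise at least $1/5$ apart in $2$-norm. It is nonempty because $\theta_n(0)=0$, and it is \emph{finite} because the unit ball of $M_{d_n}(\mathbb C)$ is compact.

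Each sequence $x=(x_n)$ with $x_n\in X_n$ lies at distance less than $1/20$ from an element $\iota(x)\in X$, which is unique by Proposition \ref{test}(1). If $\iota(x)=\iota(x')$, then $\|x-x'\|_2<1/10$, so $x_n=x_n'$ for almost all $n$. If $f\in X$, then almost all terms of a contractive lift of $f$ lie in $\{\theta_n\le\delta\}$, and hence within $1/5$ of $X_n$. This gives a sequence $x$ with $\|\iota(x)-f\|_2<1/2$, that is, $\iota(x)=f$. So $\iota$ is a bijection from the set-theoretic ultraproduct $\prod_\U X_n$ onto $X$.

Let $a$ be one of the generators of $K$ or the inverse of one, and write $v_n=u_{\kappa(a),n}$. Let $T_{a,n}:X_n\to X_n$ send each point $w$ to a point of $X_n$ nearest to $v_nwv_n^*$. If $a\cdot\iota(x)=\iota(x')$, then $\|v_nx_nv_n^*-x_n'\|_2<1/10$ for almost all $n$, which forces $T_{a,n}(x_n)=x_n'$. Thus $\iota$ identifies the ultraproduct of the maps $T_{a,n}$ with the action of $a$ on $X$.

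By \L o\'s's theorem, for almost all $n$ the maps $T_{a,n}$ satisfy the finitely many defining relations of $K$, including $T_{a,n}T_{a^{-1},n}=\mathrm{id}$. By Step 1, a fixed word for $k$ acts nontrivially on $X_n$ for almost all $n$. So $K$ has an action on a finite set in which $k$ acts nontrivially, which is (1).
\end{proof}

\begin{cor}\label{main}
The universal theory of $\R$ is not computable.
\end{cor}

\begin{proof}
Let $K$ be the group of Fact \ref{Slo}. Fix a finite generating set $S$ of $G$ that contains $\zeta(e_1)$ and the matrices $\kappa(a)$ for the generators $a$ of $K$. From a word $k=a_1^{\pm1}\cdots a_l^{\pm1}$ we can compute a word in $S$ for $z_k$, namely
\[
\zeta(e_1)\,w\,\zeta(e_1)\,w^{-1},\qquad\text{where }w=\kappa(a_1)^{\pm1}\cdots\kappa(a_l)^{\pm1}.
\]
Equality of words in $K$ is effectively enumerable, and hence so is equality of matrices over $\F_q[K]$. We may therefore list effectively all words $r_1,r_2,\dots$ in $S$ that are trivial in $G$. Reading inverses as adjoints, define, in the variables $x=(x_s)_{s\in S}$,
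\[
\psi_{k,m}(x)=\sum_{s\in S}\|x_s^*x_s-1\|_2+\sum_{i\le m}\|r_i(x)-1\|_2+\big(1\dminus\|z_k(x)-1\|_2\big),
\]
and let $\sigma_{k,m}$ be the universal sentence $\sup_x(1\dminus\psi_{k,m}(x))$. We claim that
\begin{equation}\label{reduction}
k\text{ survives in a finite quotient of }K\iff\sigma_{k,m}^\R=1\text{ for all }m.
\end{equation}

Suppose that $k$ survives. By Theorem \ref{finite}, $z_k$ survives in a finite quotient of $G$. The regular representation of that quotient gives unitaries $x_s$ in a matrix subalgebra of $\R$ that satisfy every $r_i$ and have $\|z_k(x)-1\|_2=\sqrt2$. So $\psi_{k,m}(x)=0$ for all $m$.

Suppose conversely that every $\sigma_{k,m}^\R$ equals $1$. As $\R$ is hyperfinite, for each $m$ there is a tuple $x^m$ of contractions in a matrix subalgebra with $\psi_{k,m}(x^m)<1/m$. In the ultraproduct of these matrix algebras, the tuples define unitaries that satisfy every $r_i$. They give a homomorphism $\pi$ of $G$ with $\|\pi(z_k)-1\|_2\ge1$. By Theorem \ref{finite}, $k$ survives in a finite quotient. This proves \eqref{reduction}.

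If the universal theory of $\R$ were computable, we could enumerate the pairs $(k,m)$ with $\sigma_{k,m}^\R<1$. By \eqref{reduction}, we could then enumerate the words that are trivial in every finite quotient of $K$. The remaining words can be enumerated by searching through homomorphisms from $K$ to finite groups. This would decide the problem in Fact \ref{Slo}, a contradiction.
\end{proof}

\begin{remark}
The sentences $\sigma_{k,m}$ all have the same number of variables, and only upper bounds for their values were used. So the proof shows that, already for a fixed number of variables, one cannot effectively enumerate the true inequalities $\sigma^\R\le r$ with $\sigma$ universal and $r$ rational. The failure of such an enumeration is what \cite{GH} uses to refute the Connes Embedding Problem in its G\"odelian form.
\end{remark}

\end{document}
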